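\documentclass[12pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{consequence}{Consequence}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bin}{\mathsf{in}}
\newcommand{\bout}{\mathsf{out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\vec}{\boldsymbol}
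\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\TV}{TV}
\newcommand{\Sd}{S^{\textup{dist}}}
\newcommand{\Ss}{S^{\textup{span}}}

\begin{document}

\title{Graph distances in one pass over a dynamic stream -- the full trade-off between space, stretch and density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the memory needed to approximate
distances in a graph that is read in one pass over a stream of edge
insertions and deletions. If the final graph is simple, with $n$ vertices and
at most $m \geq n$ edges, then approximating a single distance within a
factor~$t$ requires at least a constant times
$n + \min\{m,\, n\sqrt{m}/t,\, n^2/t^{3/2}\}$ bits.
The bound holds for arbitrary randomized algorithms on streams of polynomial
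length with non-negative multiplicities, and in particular for arbitrary
linear sketches. It matches the known spanner constructions for every stretch
and every density. This confirms the suggestion of Filtser, Kapralov and Nouri
that their trade-off between space $n^{1+\alpha}$ and stretch
$n^{\frac23(1-\alpha)}$ is optimal for all~$\alpha$.
\end{abstract}

\section{Introduction}

Let a graph on the vertex set $[n] := \{1,\ldots,n\}$ be given as a
\emph{dynamic stream}, that is, as a sequence of updates each of which raises
or lowers the multiplicity of one pair of vertices by one. Multiplicities start
at zero and never become negative. At the end of the stream they have to be $0$
or~$1$, so that they describe a simple graph~$\Gamma$, and $\Gamma$ has at most
$m$ edges, where $n \leq m \leq n^2$. We only admit streams of polynomial
length, for definiteness at most~$n^{11}$.

A \emph{one-pass algorithm with $S$ bits} has $2^S$ states and reads each
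update once. Its transitions and its output may also depend on the number of
the current step and on a random string, neither of which is charged to the
memory. Given a \emph{stretch} $t \geq 1$, we ask for a number
$\Delta \in [0,\infty]$ with
\begin{equation}\label{eq:task}
  \dist_\Gamma(1,2) \leq \Delta \leq t \cdot \dist_\Gamma(1,2) \,.
\end{equation}
Let $\Sd(n,m,t)$ be the least $S$ for which some algorithm
achieves~\eqref{eq:task} with probability at least $\frac23$ on every stream.
A \emph{$t$-spanner} of $\Gamma$ is a subgraph in which no distance is more
than $t$ times as large as in~$\Gamma$. If we demand a $t$-spanner as the
output, we obtain a quantity $\Ss(n,m,t) \geq \Sd(n,m,t)$.

The standard algorithms in this model, starting with Ahn, Guha and
McGregor~\cite{AGM12}, are \emph{linear sketches}. A linear sketch with $S$ bits
draws a homomorphism from $\Z^{\binom{n}{2}}$ to an abelian group of order at
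most~$2^S$ and stores the image of the vector of multiplicities. This covers
$D$ linear measurements with polynomially bounded integer coefficients, with
$S \preceq D \log n$. Since the stored value depends only on the final graph,
a sketch that works for all simple graphs is a one-pass algorithm in our sense.
What is known falls into three groups.

\begin{description}
\item[Upper bounds:]
  Filtser, Kapralov and Nouri (2021)~\cite{FKN21} construct, for
  $\alpha \in (0,1)$, a linear sketch with $\wt{O}(n^{1+\alpha})$ bits that
  yields a spanner of stretch
  \begin{equation}\label{eq:FKN}
    \wt{O}\Bigl(\min\bigl\{n^{\frac23(1-\alpha)},\, \sqrt{m}\, n^{-\alpha}\bigr\}\Bigr) \,.
  \end{equation}
  They suggest that the trade-off given by the first term is close to optimal,
  and they state the limiting case $\alpha \to 0$ as a
  conjecture~\cite[Conj~1]{FKN21}. With two passes, constant stretch is possible
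  in space $n^{1+\alpha}$ for every fixed $\alpha > 0$, see Kapralov and
  Woodruff (2014)~\cite{KW14}.
\item[Lower bounds for arbitrary algorithms:]
  Feigenbaum et al.\ (2008)~\cite{FKMSZ08} prove a bound of the form
  $n^{1+\Theta(1/t)}$. It holds without deletions and is essentially linear
  once $t \geq \log n$.
\item[Lower bounds for special sketches:]
  Chen, Khanna and Li (2022)~\cite{CKL22} show that the first term
  of~\eqref{eq:FKN} is optimal up to a factor $n^{o(1)}$ for
  $\alpha < \frac{1}{10}$, provided that each measurement involves only the
  edges at one vertex. They count real measurements and use edge weights of
  bounded ratio. Assadi, Kapralov and Yu (2023)~\cite{AKY23} obtain a matching
  lower bound for a family of sketches built from random Gaussian projections.
  For the related problem of weighted spectral sparsification
  see~\cite{CKL22,CCY26}.
\end{description}

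We remove the restrictions on the algorithm and on the range of parameters.
By Theorem~\ref{thm:main}, for large $n$, all $n \leq m \leq n^2$ and all
$t \geq 1$,
\begin{equation}\label{eq:intro}
  \Sd(n,m,t) \succeq n + \min\left\{m,\; \frac{n\sqrt{m}}{t},\; \frac{n^2}{t^{3/2}}\right\} .
\end{equation}
No logarithmic factor is lost. We point out two conclusions.

\begin{consequence}
  Both trade-offs in~\eqref{eq:FKN} are optimal wherever they improve on each
  other and on storing the graph. Up to logarithmic factors, $\Sd$ and $\Ss$
  equal the right-hand side of~\eqref{eq:intro},
  see Corollary~\ref{cor:complexity}.
\end{consequence}

The proof starts from an idea of Kunsch, Novak and Wnuk~\cite{KNW24} in
randomized approximation. They hide a spike from an arbitrary measurement matrix
by putting noise on a small random set of coordinates. This works because
randomly chosen columns of any matrix dominate a large share of the other
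columns~\cite[Lem~2.6]{KNW24}. Noise of this kind is what distance problems call
for: most coordinates must remain exactly zero, since a stray edge is a
shortcut. Our spike is an edge $uv$, and our noise lives on a randomly placed
chain of layers from $u$ to~$v$, similar to the instance proposed
in~\cite{FKN21}. We apply the domination principle in an entropy form,
Lemma~\ref{lem:info}\,(b), successively to blocks, rows and columns of the
adjacency matrix.

The principle does not reach the edge $uv$ directly, because that edge is the
only long one and is not exchangeable with the noisy ones. We therefore pass to
a dual estimation problem, where local information can be carried along the
chain. The new steps are Lemma~\ref{lem:dictionary}, which turns the problem
into the synchronization of scalar phases, and Lemma~\ref{lem:sync}, which
synchronizes them across about $J^2$ layers of width~$J$. This square is the
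source of the exponent~$\frac32$.

\begin{consequence}
  For constant stretch, one pass requires $\Omega(m)$ bits, which is, up to a
  logarithm, the cost of storing the graph. On dense graphs a second pass saves
  a factor $n^{1-\gamma}$, for any $\gamma > 0$ and a suitable constant stretch,
  see Corollary~\ref{cor:gap}.
\end{consequence}

For linear sketches, one pass corresponds to non-adaptive measurements, so this
is a gain from a single round of adaption.

\subsection*{Notation}

We write $f \preceq g$ if $f \leq Cg$ with an absolute constant~$C$, and
$\wt{O}$ hides powers of $\log n$. Logarithms are natural. The symbol $\TV$
stands for the total variation distance, $h$ for differential entropy and $I$ for
mutual information.

The unit circle $\T \subset \mathbb{C}$ and its powers carry the uniform
probability measure, to which all densities refer. Products and conjugates of
vectors are taken coordinatewise. For $\vec{\theta} \in \T^E$ and
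$\vec{z} \in \Z^E$ let $\vec{\theta}^{\vec{z}} := \prod_e \theta_e^{z_e}$. We put
$\ph(z) := z/|z|$ and $\ph(0) := 1$, so that $|\ph(z) - x| \leq 2|z-x|$ for
$x \in \T$.

An \emph{observation} of a $\T$-valued random variable $X$ is the product $X\nu$
with a fresh independent \emph{noise} variable $\nu$ of density
\begin{equation*}
  q(\nu) := 1 + \tfrac12 \Re \nu \,, \qquad\text{so that}\quad \E \nu = \tfrac14 \,.
\end{equation*}
If $\vec{Y}$ consists of observations of the coordinates of $\vec{X}$, with noise
independent of $(\vec{X},W)$, we abbreviate
$\I(\vec{Y} \mid W) := I(\vec{X};\vec{Y} \mid W)$. The rules for this quantity are
collected in Appendix~\ref{sec:app}. Functions on a finite set or list $A$ carry
the normalized inner product $\ip{f}{g} := \frac{1}{\#A}\sum_{a \in A} \ol{f(a)}g(a)$
and the associated norm $\|\cdot\|_A$, or just $\|\cdot\|$.

\section{A lower bound for one-pass algorithms}

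\subsection{The average-case setting and its dual}
\label{sec:average}

The random input depends on positive integers $s,j,d,J,N$ with
\begin{equation}\label{eq:parameters}
  j \leq \frac{s}{2}\,, \qquad d = \lceil 2t \rceil + 1\,, \qquad
  N \geq 2dJ + 9J^2, \qquad 3s(2N+4) + 3 \leq n \,.
\end{equation}
Within $\{3,\ldots,n\}$ fix a set of $2s(2N+4)+1$ \emph{rows} and a disjoint set
of $s(2N+4)$ \emph{columns}. Let $E$ be the set of pairs formed by a row and a
column.

The \emph{layout} $\Pi$ consists of independent uniformly random orderings of the
rows and of the columns. The last row is called~$u$. We cut the other rows into
$2N+4$ lists $H_a$ of length~$2s$, with halves $H_a^1$ and $H_a^2$, and the
columns into $2N+4$ lists $B_a$ of length~$s$. The pair $(H_a,B_a)$ is
\emph{block}~$a$. There are $N$ \emph{ordinary} blocks $a \in [N]$ and four
special blocks $\bin,\bin',\bout,\bout'$. These $N+4$ blocks are \emph{active},
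and the other $N$ blocks form the \emph{reservoir}. In an active block, the first
$j$ columns are \emph{training columns}, and the others form the set $T_a$ of
\emph{test columns}.

With independent randomness we then choose the \emph{route}. It consists of a
uniformly random column $v \in T_{\bout}$ and of uniformly random disjoint lists
\begin{equation*}
  L_1,\ldots,L_d,\; K_1,\ldots,K_{d-1} \subset [N]
\end{equation*}
of $J$ distinct elements each. Let $a_i$ be the first element of~$L_i$. The
triples $(\bin,a_1,\bin')$ and $(a_d,\bout,\bout')$, and those in
$L_i \times L_{i+1} \times K_i$ for $i < d$, are called \emph{used}. Put
\begin{equation*}
  G := \bigl(\{u\} \times B_{\bin}\bigr)
       \;\cup\; \bigcup_{\text{all blocks } a} H_a \times B_a
       \;\cup \bigcup_{(a,b,c) \text{ used}} H_c \times (B_a \cup B_b) \,.
\end{equation*}
Then $uv \notin G$ and
\begin{equation}\label{eq:edges}
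  \#G \preceq N s^2 + d J^2 s^2 .
\end{equation}
We assume $\#G + 3 \leq m$. With independent fair bits $\chi$ and $\sigma_e$, and
with unit vectors $\vec{1}_e \in \Z^E$, define
\begin{equation}\label{eq:input}
  \vec{X} := \chi\,\vec{1}_{uv} + \sum_{e \in G} \sigma_e \vec{1}_e \,.
\end{equation}
The graph $\Gamma$ consists of the support of $\vec{X}$ and the two edges
$\{1,u\}$ and $\{2,v\}$.

If $\chi = 1$, then $\dist_\Gamma(1,2) = 3$. For the other case, give $u$ the
level~$0$, and give the vertices in the blocks of
$\bin, \bin', L_1, K_1, L_2, \ldots, L_d, \bout', \bout$ the levels
$1,\ldots,2d+3$, in this order. An edge of $G$ changes the level by at most one,
and the remaining blocks are not connected to~$u$. Thus $\chi = 0$ implies
$\dist_\Gamma(1,2) \geq 2d+5 > 3t$, and any output satisfying~\eqref{eq:task}
reveals~$\chi$.

The \emph{dual experiment} is the following. Draw $\vec{\theta}$ uniformly from
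$\T^E$, and let $y_e$ be an observation of $\theta_e$ for every $e \in E$. For
$A \subseteq E$ write $\vec{y}_A := (y_e)_{e \in A}$. For a finite list
$\mathcal{Z}$ of vectors in $\Z^E$, let $\vec{y}^{\mathcal{Z}}$ consist of one
observation of $\vec{\theta}^{\vec{\zeta}}$ for each $\vec{\zeta}$ in the list. We
call
\begin{equation*}
  \I\bigl(\vec{y}_E \mid \vec{y}^{\mathcal{Z}}\bigr)
\end{equation*}
the \emph{defect} of~$\mathcal{Z}$. The first lemma says that an algorithm with
little memory tolerates additional noise along lists of small defect. Padding a
stream and studying large Fourier coefficients given the memory states is a known
way to reduce streaming to sketching, see~\cite{HLY19,JLY26} and the earlier
reduction~\cite{LNW14}. We prove the version we need.

\begin{lemma}\label{lem:padding}
  Let $n$ be large and $S = \Sd(n,m,t)$. There are lists
  $\mathcal{Z}^1 = (\vec{\zeta}_i)_{i=1}^{P}$ and
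  $\mathcal{Z}^2 = (\vec{\zeta}_i)_{i=P+1}^{2P}$, each of defect at most
  $R \preceq S + \log n$, and a function $\Psi$ such that
  \begin{equation*}
    \P\Bigl(\Psi\Bigl(\vec{X} + \sum_{i=1}^{2P} \sigma_i' \vec{\zeta}_i,\; u,\; v\Bigr) = \chi\Bigr)
      \geq \frac35 \,,
  \end{equation*}
  where the $\sigma_i'$ are further independent fair bits.
\end{lemma}
\begin{proof}
  Put $P := n^3$ and $Q := n^5$. Let $\mu$ be the law of a vector in $\Z^E$ with
  independent binomial coordinates with parameters $Q$ and~$\frac12$. We run the
  algorithm on the following stream. In round $i = 1,\ldots,2P$ we insert, in a
  fixed order, a multigraph $\vec{\xi}_i \sim \mu$ that is independent of
  everything else. Then we apply the update $\vec{X} - \sum_i \vec{\xi}_i$ in a
  fixed order, moving each coordinate monotonically. Last, we insert $\{1,u\}$ and
  $\{2,v\}$. This is an admissible stream with final graph~$\Gamma$.

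  Let $\pi$ record the random string, as well as the state and the step number
  after each round. Given the record so far, the entry for round $i$ is a function
  of $\vec{\xi}_i$ with at most $2^S n^{12}$ values. Hence, given~$\pi$, the
  $\vec{\xi}_i$ are independent with laws $\mu(\,\cdot \mid A_i)$ for certain sets
  $A_i$, and with probability at least $1 - 2/n$ we have
  \begin{equation}\label{eq:dense}
    \mu(A_i) \geq 2^{-S} n^{-16} \qquad\text{for all } i \,.
  \end{equation}
  Given $\pi$, we may generate $\vec{\xi}_i$ by drawing
  $\vec{\xi}_i^0,\vec{\xi}_i^1$ independently from $\mu(\,\cdot \mid A_i)$ and
  selecting the one with upper index~$\sigma_i'$. With
  $\vec{\zeta}_i := \vec{\xi}_i^0 - \vec{\xi}_i^1$,
  \begin{equation*}
    \vec{X} - \sum_i \vec{\xi}_i
      = \vec{X} + \sum_i \sigma_i' \vec{\zeta}_i - \sum_i \vec{\xi}_i^0 \,.
  \end{equation*}
  Once $\pi$ and all $\vec{\xi}_i^0,\vec{\xi}_i^1$ are fixed, the resulting guess
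  for $\chi$ thus has the form stated in the lemma. Since
  $\frac23 - \frac1{20} > \frac35$, it remains to show that both defects are at most
  $R$ with probability at least~$\frac{19}{20}$.

  Fix $\pi$ with~\eqref{eq:dense}, and consider the first list. Define
  \begin{equation*}
    F(\vec{\delta})
      := \frac1P \sum_{i=1}^P \bigl|\E[\vec{\delta}^{\vec{\xi}_i} \mid \pi]\bigr|^2
      = \frac1P \sum_{i=1}^P \E[\vec{\delta}^{\vec{\zeta}_i} \mid \pi] \,,
    \qquad \vec{\delta} \in \T^E .
  \end{equation*}
  Let $\vec{\delta}_1,\ldots,\vec{\delta}_M$ be a maximal subset of
  $\{F \geq \frac12\}$ with mutual distances greater than $1/n$ in the maximum norm.
  Clearly $M \leq (7n)^{n^2}$. The functions
  $\vec{\xi} \mapsto \vec{\delta}_l^{\vec{\xi}}$ are unit vectors in $L_2(\mu)$, and
  their mutual inner products have modulus at most
  $(1 - \frac{1}{4n^2})^{Q/2} \leq e^{-n^3/8}$. Their Gram matrix therefore has norm
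  at most~$2$. Testing with the density of $\mu(\,\cdot \mid A_i)$ with respect to
  $\mu$ gives $\sum_l |\E[\vec{\delta}_l^{\vec{\xi}_i} \mid \pi]|^2 \leq 2/\mu(A_i)$.
  Averaging over $i$, we obtain
  \begin{equation*}
    M \leq 4 \cdot 2^S n^{16} .
  \end{equation*}

  Let $y_i = \vec{\theta}^{\vec{\zeta}_i}\nu_i$ be the observations for the list,
  and let $\wh{\vec{\theta}}$ maximize
  $\sum_{i \leq P} \Re(\ol{y_i}\,\vec{\vartheta}^{\vec{\zeta}_i})$ over
  $\vec{\vartheta} \in \T^E$. Then $\wh{\vec{\theta}}\,\ol{\vec{\theta}}$ maximizes
  \begin{equation*}
    \wt{F}(\vec{\delta}) := \frac4P \sum_{i=1}^P \Re\bigl(\ol{\nu_i}\,\vec{\delta}^{\vec{\zeta}_i}\bigr) .
  \end{equation*}
  This is an average of independent bounded terms, its mean is $F(\vec{\delta})$,
  and it is $4n^7$-Lipschitz in the maximum norm. We apply Hoeffding's inequality on
  an $n^{-8}$-net with $\exp(O(n^2\log n))$ points. It shows that
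  $\sup |\wt{F} - F| \leq \frac14$ except with probability~$n^{-2}$. In that case
  $F(\wh{\vec{\theta}}\,\ol{\vec{\theta}}) \geq \frac12$, because
  $F(1,\ldots,1) = 1$. Let $l$ be the index for which $\vec{\delta}_l$ is closest to
  $\wh{\vec{\theta}}\,\ol{\vec{\theta}}$. Then
  $\E|\theta_e - \wh{\theta}_e \ol{\delta_{l,e}}|^2 \leq 5n^{-2}$ for every~$e$. By
  Lemma~\ref{lem:info}\,(a) and~(c), the expected defect is
  \begin{equation*}
    \I\bigl(\vec{y}_E \mid \vec{y}^{\mathcal{Z}^1}, \mathcal{Z}^1\bigr)
      \leq \log M + \sum_{e \in E} \I\bigl(y_e \mid \vec{y}^{\mathcal{Z}^1}, \mathcal{Z}^1, l\bigr)
      \leq \log M + 2 \,.
  \end{equation*}
  The second list is treated in the same way. Markov's inequality with
  $R := 100\,(\log(4 \cdot 2^S n^{16}) + 2)$ leaves a total failure probability of at
  most $\frac2n + \frac{2}{100} \leq \frac1{20}$.
\end{proof}

The next lemma shows that noise hides a vector $\vec{z}$ whenever the corresponding
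observations reveal $\vec{\theta}^{\vec{z}}$. It is a form of the bound for covariant
phase estimation~\cite{Hol82}, and a similar duality underlies Regev's
reduction~\cite{Reg09}.

\begin{lemma}\label{lem:duality}
  Let $\vec{z},\vec{z}_1,\ldots,\vec{z}_M \in \Z^E$, and let $p$ be the law of
  $\sum_i \sigma_i \vec{z}_i$ with independent fair bits~$\sigma_i$. If
  $\wh{\theta} \in \T$ is a randomized function of one observation of each
  $\vec{\theta}^{\vec{z}_i}$, then
  \begin{equation*}
    \TV\bigl(p,\, p(\,\cdot + \vec{z})\bigr)^2 \leq \E\bigl|\wh{\theta} - \vec{\theta}^{\vec{z}}\bigr|^2 .
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $y_i$ be $\vec{\theta}^{\vec{z}_i}$ times noise of density $1 + \Re\nu$.
  Replacing $y_i$ with probability $\frac12$ by a uniform point of $\T$ produces an
  observation. So we may regard $\wh{\theta}$ as a randomized function
  of~$\vec{y} = (y_i)_i$, with conditional mean $\varphi(\vec{y})$ of modulus at most
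  one. Given $\vec{\theta}$, the density of $\vec{y}$ is
  \begin{equation*}
    \prod_{i=1}^M \frac{|1 + \ol{y_i}\,\vec{\theta}^{\vec{z}_i}|^2}{2}
      = \Bigl|\sum_{\vec{x} \in \Z^E} \vec{\theta}^{\vec{x}} g_{\vec{x}}(\vec{y})\Bigr|^2,
    \qquad
    g_{\vec{x}}(\vec{y}) := 2^{-M/2}
      \sum_{\substack{\vec{\sigma} \in \{0,1\}^M\\ \sum_i \sigma_i\vec{z}_i = \vec{x}}} \ol{\vec{y}}^{\,\vec{\sigma}} .
  \end{equation*}
  Parseval's identity gives $\int |g_{\vec{x}}|^2 = p(\vec{x})$. We integrate over
  $\vec{\theta}$ first and then use the Cauchy--Schwarz inequality:
  \begin{equation*}
    \Re \E\bigl[\wh{\theta}\;\ol{\vec{\theta}^{\vec{z}}}\bigr]
      = \Re \sum_{\vec{x}} \int \varphi\, g_{\vec{x}+\vec{z}}\,\ol{g_{\vec{x}}}
      \leq \sum_{\vec{x}} \sqrt{p(\vec{x}+\vec{z})\,p(\vec{x})} =: \beta \,.
  \end{equation*}
  The claim follows from the standard estimate
  $\TV^2 \leq 1 - \beta^2 \leq 2 - 2\beta$.
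\end{proof}

Our task is now to estimate $\theta_{uv}$ from $\vec{y}_G$,
$\vec{y}^{\mathcal{Z}^1}$ and $\vec{y}^{\mathcal{Z}^2}$, knowing the layout and the
route.

\subsection{Learning one row from small bicliques}
\label{sec:local}

Fix two lists of defect at most $R$, and put
\begin{equation*}
  k := 1 + \frac{R}{Ns} \,.
\end{equation*}
This plays the role of the memory per vertex. For $\iota = 1,2$ let
$\vec{y}^{(\iota)}$ consist of $\vec{y}^{\mathcal{Z}^\iota}$ and of the observations on
$H_a^\iota \times B_a$ for all reservoir blocks~$a$. Expectations and conditional
informations include the average over the layout. The following lemma is our
counterpart of~\cite[Lem~2.6]{KNW24}.

\begin{lemma}\label{lem:row}
  Let $c$ be an active block, and let $\vec{w} = (w_1,\ldots,w_{j+1})$ be the columns
  at fixed distinct positions in active blocks. Then, for $\iota = 1,2$,
  \begin{equation*}
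    \I\bigl(\vec{y}_{\{u\} \times \vec{w}} \bigm| \vec{y}_{H_c^\iota \times \vec{w}},\, \vec{y}^{(\iota)},\, \Pi\bigr) \leq k \,.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $H'$ be $H_c^\iota$ with its last row replaced by~$u$. Complete $\vec{w}$ to a
  list $B'$ of $s$ columns at fixed active positions. Then $H' \times B'$ and the $N$
  reservoir bicliques $H_a^\iota \times B_a$ are vertex-disjoint and exchangeable.
  Given $\vec{y}^{\mathcal{Z}^\iota}$ and $\Pi$, their observations together carry
  information at most~$R$. Lemma~\ref{lem:info}\,(a) and~(b) yield
  \begin{equation*}
    \I\bigl(\vec{y}_{H' \times \vec{w}} \mid \vec{y}^{(\iota)}, \Pi\bigr)
      \leq \I\bigl(\vec{y}_{H' \times B'} \mid \vec{y}^{(\iota)}, \Pi\bigr)
      \leq \frac{R}{N+1} \,.
  \end{equation*}
  The $s$ rows of $H'$ are exchangeable as well. By Lemma~\ref{lem:info}\,(b) again,
  row $u$ carries information at most $R/(Ns)$ given the other $s-1$ rows.
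  Conditioning on the last row of $H_c^\iota$ cannot increase this.
\end{proof}

We now solve the estimation problem locally, on small edge sets called
\emph{gadgets}. Every active block $a \neq \bin$ has its own gadget $H_a \times B_a$,
and the gadget of the block $\bin$ is $(H_{\bin} \cup \{u\}) \times B_{\bin}$. We
denote the gadget of a block by the name of the block. For distinct active blocks
$a,b,c$ there is also the \emph{link gadget} $H_c \times (B_a \cup B_b)$, which does
not depend on the order of $a$ and~$b$. We consider link gadgets for all triples,
used or not.

For every gadget $g$, draw $\vec{\theta}^g \in \T^E$ from the conditional law of
$\vec{\theta}$ given $(\Pi, \vec{y}^{(1)}, \vec{y}^{(2)}, \vec{y}_g)$, using fresh
randomness. The error of this sample in row $u$ is the function
\begin{equation*}
  \delta^g(w) := \theta^g_{uw}\,\ol{\theta_{uw}} \,.
\end{equation*}
The samples have two basic properties.
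\begin{enumerate}[(P1)]
  \item Jointly with $(\Pi, \vec{y}^{(1)}, \vec{y}^{(2)}, \vec{y}_g)$, the sample
    $\vec{\theta}^g$ has the same law as~$\vec{\theta}$.
  \item The vector $\vec{\theta}$ is independent of the triple formed by $\Pi$, the
    noise variables, and $\vec{\theta}^g\,\ol{\vec{\theta}}$.
\end{enumerate}
The first holds by definition. For the second, write the observations used for $g$ as
$\vec{\theta}^{\vec{z}_i}\nu_i$. Given $\Pi$, $\vec{\theta}$ and the noise, Bayes'
formula shows that $\vec{\theta}^g\,\ol{\vec{\theta}}$ has a density proportional to
$\vec{\delta} \mapsto \prod_i q(\nu_i\,\ol{\vec{\delta}^{\vec{z}_i}})$, which does not
involve~$\vec{\theta}$.

In general $\delta^g$ is far from~$1$, since row $u$ is not observed. We show that on
the columns of $g$ it is close to one of a few functions that are defined on
\emph{all} test columns. Let $T$ be the union of the sets $T_a$. Let $\Pi_0$ be the
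part of the layout consisting of the row ordering, the reservoir columns and the
training columns. Then $\Pi_0$ determines~$T$, and given $\Pi_0$ each $T_a$ is a
uniformly random subset of $T$ of size $s-j$.

\begin{lemma}\label{lem:dictionary}
  For every gadget $g$ there are a set $\D_g$ of at most $3^j$ functions $T \to \T$,
  determined by~$\Pi_0$, and a random element $f_g \in \D_g$ such that
  \begin{equation*}
    \E\|\delta^g - f_g\|_{T_a}^2 \preceq \frac{k}{j}
  \end{equation*}
  for each block $a$ whose columns belong to~$g$. For $g = \bin$ we can take
  $\D_g = \{1\}$.
\end{lemma}
\begin{proof}
  Let $H_c$ be the row list of~$g$. Let $w_1,\ldots,w_j$ be the training columns of one
  fixed block whose columns belong to~$g$, and let $w_{j+1}$ be the column at any fixed
  test position of~$g$. Permuting these $j+1$ positions in the layout does not change
  the edge set~$g$.

  If $g = \bin$, then all observations in Lemma~\ref{lem:row} are among those used
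  for~$\vec{\theta}^g$. By Lemma~\ref{lem:info}\,(b) and~(c), the expected conditional
  variance of $\theta_{uw_{j+1}}$ is at most $32k/j$. The quantity
  $\E|\delta^g(w_{j+1}) - 1|^2$ equals twice this variance, which proves the claim.

  Now let $g \neq \bin$. Let $\Lambda$ consist of the row ordering, the reservoir
  columns and $\vec{w} = (w_1,\ldots,w_{j+1})$. Let $\vec{W} = (W_i)_{i \leq j+1}$ be
  observations of the values $\delta^g(w_i)$. We claim that
  \begin{equation}\label{eq:2k}
    \I(\vec{W} \mid \Lambda) \leq 2k \,.
  \end{equation}
  Put $\vec{D}_\iota := (\vec{y}_{H_c^\iota \times \vec{w}}, \vec{y}^{(\iota)})$, and let
  $\vec{\nu}_\iota$ be the noise in these observations. The products
  $W_i' := W_i\,\theta_{uw_i}$ are observations of $\theta^g_{uw_i}$, and
  $\vec{D}_\iota$ is a function of $(\Lambda,\vec{\nu}_\iota,\vec{\theta})$. Therefore
  \begin{align*}
    \I(\vec{W} \mid \Lambda,\vec{\nu}_\iota)
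      &= \I(\vec{W} \mid \Lambda,\vec{\nu}_\iota,\vec{\theta})
       = \I(\vec{W}' \mid \Lambda,\vec{\nu}_\iota,\vec{\theta}) \\
      &\leq \I(\vec{W}' \mid \Lambda,\vec{D}_\iota)
       = \I(\vec{y}_{\{u\} \times \vec{w}} \mid \Lambda,\vec{D}_\iota)
       \leq k \,.
  \end{align*}
  The first equality is (P2) and the last one is~(P1). The final bound is
  Lemma~\ref{lem:row}, since the law of the observations there depends on $\Pi$ only
  through~$\Lambda$. Given $\Lambda$, the vectors $\vec{\nu}_1$ and $\vec{\nu}_2$ are
  independent. Hence
  \begin{align*}
    2\,\I(\vec{W} \mid \Lambda) - 2k
      &\leq I(\vec{\nu}_1;\vec{W} \mid \Lambda) + I(\vec{\nu}_2;\vec{W} \mid \Lambda) \\
      &\leq I(\vec{\nu}_1,\vec{\nu}_2;\vec{W} \mid \Lambda)
       = \I(\vec{W} \mid \Lambda) - \I(\vec{W} \mid \Lambda,\vec{\nu}_1,\vec{\nu}_2) \,.
  \end{align*}
  The subtracted term is non-negative, and \eqref{eq:2k} follows.

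  Given the row ordering and the reservoir columns, the triples
  $(w_i,\delta^g(w_i),W_i)$ are exchangeable. By~\eqref{eq:2k} and
  Lemma~\ref{lem:info}\,(b) and~(c), the value $\delta^g(w_{j+1})$ can be predicted from
  $(\Lambda,W_1,\ldots,W_j)$ with mean square error at most $64k/j$.

  Finally we discretize. For $i \leq j$ draw independently a cube root of unity $V_i$,
  choosing $\omega$ with probability $\frac13\bigl(1 + \Re(\ol{\omega}\,\delta^g(w_i))\bigr)$.
  Its conditional mean is $\frac12\delta^g(w_i)$. So we may generate $W_i$ from $V_i$
  by sampling from the density $x \mapsto 1 + \Re(x\,\ol{V_i})$. Consequently, the
  predictor
  \begin{equation}\label{eq:predictor}
    \ph \E\bigl[\delta^g(w_{j+1}) \mid \Lambda, V_1,\ldots,V_j\bigr]
  \end{equation}
  has mean square error at most $256k/j$. Let $f_g$ be~\eqref{eq:predictor} regarded as
  a function of the entry $w_{j+1}$ of~$\Lambda$, with the value $1$ on conditions of
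  probability zero. By symmetry it is the same function for every test position of~$g$.
  It is determined by $\Pi_0$ and $(V_1,\ldots,V_j)$, and the $3^j$ possible values of
  this vector give the set~$\D_g$.
\end{proof}

We do not know $f_g$, but two gadgets with common columns can be compared. As in
sample compression~\cite{LW86}, the comparison then extends to columns that neither
gadget contains, in particular to~$v$. Put
\begin{equation*}
  \phi_a := f_a(v) \quad\text{for active blocks } a \,, \qquad
  \eta := \frac{k}{j} + \sqrt{\frac{j}{s}} \,.
\end{equation*}
Since $v$ is uniform in $T_{\bout}$, Lemma~\ref{lem:dictionary} gives
\begin{equation}\label{eq:ends}
  \phi_{\bin} = 1 \,, \qquad
  \E\bigl|\theta^{\bout}_{uv}\,\ol{\phi_{\bout}} - \theta_{uv}\bigr|^2 \preceq \eta \,.
\end{equation}

\begin{lemma}\label{lem:link}
  For distinct active blocks $a,b,c$ with link gadget $g$ there is a number
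  $Z(a,b,c) \in \T$, computed from $\Pi$, $v$, $\vec{\theta}^a$, $\vec{\theta}^b$ and
  $\vec{\theta}^g$, such that
  \begin{equation*}
    Z(b,a,c) = \ol{Z(a,b,c)} \qquad\text{and}\qquad
    \E\bigl|Z(a,b,c) - \phi_a\ol{\phi_b}\bigr|^2 \preceq \eta \,.
  \end{equation*}
\end{lemma}
\begin{proof}
  The function $\delta^a\,\ol{\delta^g}$ is known, as its value at $w$ is
  $\theta^a_{uw}\,\ol{\theta^g_{uw}}$. Let $\wh{f}_{a,g}$ be a best approximation to it
  in the norm $\|\cdot\|_{T_a}$ from the set
  $\mathcal{F} := \{f\ol{f'} \colon f \in \D_a,\, f' \in \D_g\}$. Since
  $f_a\ol{f_g} \in \mathcal{F}$,
  \begin{equation*}
    \bigl\|\wh{f}_{a,g} - f_a\ol{f_g}\bigr\|_{T_a}
      \leq 2\,\bigl\|\delta^a\ol{\delta^g} - f_a\ol{f_g}\bigr\|_{T_a}
      \leq 2\,\|\delta^a - f_a\|_{T_a} + 2\,\|\delta^g - f_g\|_{T_a} \,.
  \end{equation*}
  There are at most $81^j$ functions $|f-f'|^2$ with $f,f' \in \mathcal{F}$. They take
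  values in $[0,4]$ and are determined by~$\Pi_0$. We apply~\eqref{eq:uniform} to them
  twice, to pass from $T_a$ to $T$ and from $T$ to~$T_{\bout}$. With
  Lemma~\ref{lem:dictionary} this gives
  \begin{equation*}
    \E\bigl|\wh{f}_{a,g}(v) - \phi_a\ol{f_g(v)}\bigr|^2
      = \E\bigl\|\wh{f}_{a,g} - f_a\ol{f_g}\bigr\|_{T_{\bout}}^2
      \preceq \frac{k}{j} + \sqrt{\frac{j}{s}} \,.
  \end{equation*}
  The same holds for~$b$. In
  $Z(a,b,c) := \wh{f}_{a,g}(v)\,\ol{\wh{f}_{b,g}(v)}$ the unknown factor $f_g(v)$
  cancels.
\end{proof}

\subsection{Synchronizing phases along a chain}

It remains to combine the relative phases $Z(a,b,c)$ along the route. Their accuracy
is only a small constant, whereas the number $d$ of layers is large. We use leading
singular vectors, in the spirit of Singer~\cite{Sin11}. For synchronization over long
distances see~\cite{AMMSS18}, and for the alignment of local posterior samples
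see~\cite{ElA21}. In our situation the errors form an arbitrary fixed array, so all
cancellation has to come from the random choice of the layers.

\begin{lemma}\label{lem:sync}
  Let $\phi_a \in \T$ and $Z(a,b,c) = \ol{Z(b,a,c)} \in \T$ be fixed numbers, for
  distinct $a,b,c \in [N]$. Let $\eps$ be the average of
  $|Z(a,b,c) - \phi_a\ol{\phi_b}|^2$ over these triples, and draw the lists $L_i,K_i$ as
  in Section~\ref{sec:average}. There is a rule that computes a number $\Phi \in \T$
  from the values of $Z$ on the sets $L_i \times L_{i+1} \times K_i$ such that
  \begin{equation*}
    \E\bigl|\Phi - \phi_{a_1}\ol{\phi_{a_d}}\bigr|^2 \preceq \eps + \frac1J + \frac{d}{J^2} \,.
  \end{equation*}
\end{lemma}
\begin{proof}
  For $i < d$ define an operator from functions on $L_{i+1}$ to functions on $L_i$ by
  \begin{equation*}
    (M_i\vec{x})(a) := \frac{1}{J^2}\sum_{b \in L_{i+1}}\sum_{c \in K_i} Z(a,b,c)\,\vec{x}(b) \,.
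  \end{equation*}
  Choose unit vectors with $M_i\vec{r}_i = \|M_i\|\,\vec{l}_i$, and put
  \begin{equation*}
    \Phi := \ph\Bigl(\vec{l}_1(a_1) \cdot \prod_{i=1}^{d-2} \ip{\vec{r}_i}{\vec{l}_{i+1}} \cdot \ol{\vec{r}_{d-1}(a_d)}\Bigr) .
  \end{equation*}
  We will only examine $\Phi$ on an event where the leading singular values are simple
  and the product is non-zero. There $\Phi$ does not depend on the choice of the singular
  vectors, and replacing $Z(a,b,c)$ by $\ol{\phi_a}Z(a,b,c)\phi_b$ multiplies it by
  $\ol{\phi_{a_1}}\phi_{a_d}$. So we may assume that all $\phi_a$ equal~$1$. We may also
  assume $\eps \leq 10^{-6}$, as the claim is trivial otherwise. Put $Z := 1$ on triples
  with a repeated entry.

  \emph{Step 1: A reference vector.}
  The kernel $\frac1N\sum_{c} Z(a,b,c)$ defines a self-adjoint operator on functions
  on~$[N]$, with respect to the uniform probability measure. It is within distance
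  $\sqrt{\eps}$ of the projection onto the constants. Its largest eigenvalue therefore
  satisfies $\lambda \geq 1 - \sqrt{\eps}$. Let $\psi$ be a unit eigenfunction with
  $\ip{1}{\psi} \geq 0$. Then $\|\lambda\psi - \ip{1}{\psi}\| \leq \sqrt{\eps}$, and the
  kernel is bounded by one. Hence
  \begin{equation*}
    \|\psi - 1\| \leq 4\sqrt{\eps} \,, \qquad \max_a |\psi(a)| \leq \frac1\lambda \leq 2 \,.
  \end{equation*}
  Let $\vec{x}_i$ be the restriction of $\psi$ to $L_i$, and define
  \begin{equation*}
    \rho_i := \|M_i\vec{x}_{i+1} - \lambda\vec{x}_i\| + \|M_i^*\vec{x}_i - \lambda\vec{x}_{i+1}\| \,,
    \qquad
    \tau_i := \Im\ip{\vec{x}_i}{M_i\vec{x}_{i+1}} \,.
  \end{equation*}
  Let $\Omega_i$ be the event that $\rho_i$, $\|\vec{x}_i - 1\|$, $\|\vec{x}_{i+1} - 1\|$
  and $\|Z-1\|_{L_i \times L_{i+1} \times K_i}$ are all at most~$\frac{1}{100}$.

  \emph{Step 2: Moments for one link.} We show
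  \begin{equation}\label{eq:moments}
    \E\rho_i^4 \preceq J^{-2}, \qquad \E\tau_i^2 \preceq J^{-2}, \qquad \P(\Omega_i^c) \preceq J^{-2}.
  \end{equation}
  Only the $3J$ entries of $L_i,L_{i+1},K_i$ are involved. Since $N \geq 9J^2$, that many
  independent uniform elements of $[N]$ are distinct with probability at least~$\frac12$.
  At the cost of a factor~$2$ we may thus take the entries independent, with vectors
  indexed by the positions in the lists.

  Given an entry $a$ of $L_i$, the number $(M_i\vec{x}_{i+1})(a)$ has mean
  $\lambda\psi(a)$. It changes by at most $4/J$ if one entry of $L_{i+1}$ or $K_i$ is
  changed. By~\eqref{eq:mcdiarmid} its fourth central moment is $\preceq J^{-2}$. The
  same holds for $M_i^*\vec{x}_i$, and Jensen's inequality gives the first bound. The
  squares of the other three quantities in the definition of $\Omega_i$ have means at
  most $16\eps < \frac12 \cdot 10^{-4}$ and differences at most $9/J$. So
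  \eqref{eq:mcdiarmid} and Markov's inequality give the third bound.

  The variable $\tau_i$ is an average of $J^3$ terms
  $\Im\bigl(\ol{\psi(a)}Z(a,b,c)\psi(b)\bigr)$, each bounded by~$4$. Given $a$, such a
  term has mean $\Im(\lambda|\psi(a)|^2) = 0$, and likewise given~$b$. Given $c$, its mean
  is zero because $Z(\cdot,\cdot,c)$ is Hermitian. Two terms are therefore orthogonal
  unless they share at least two positions, which happens for a fraction at most $3/J^2$
  of the pairs. This proves the second bound.

  \emph{Step 3: The local phase errors are of second order.}
  On $\Omega_i$ we have $0.99 \leq \|M_i\| \leq 1$, and the other singular values of $M_i$
  are at most~$0.01$. Let $\vec{x}_i'$ be the component of $\vec{x}_i$ orthogonal
  to~$\vec{l}_i$, and let $\vec{x}_{i+1}''$ be the component of $\vec{x}_{i+1}$ orthogonal
  to~$\vec{r}_i$. Projecting the two residuals in $\rho_i$ onto these orthogonal
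  complements gives $(\lambda - 0.01)(\|\vec{x}_i'\| + \|\vec{x}_{i+1}''\|) \leq \rho_i$,
  so
  \begin{equation}\label{eq:perp}
    \|\vec{x}_i'\| + \|\vec{x}_{i+1}''\| \leq 2\rho_i \,.
  \end{equation}
  Define, with principal values of the argument,
  \begin{align*}
    \alpha_i &:= \arg\bigl(\ip{\vec{x}_i}{\vec{l}_i}\ip{\vec{r}_i}{\vec{x}_{i+1}}\bigr)
      &&\text{on } \Omega_i \,, \\
    \beta_i &:= \arg\bigl(\ip{\vec{x}_{i+1}}{\vec{r}_i}\ip{\vec{r}_i}{\vec{l}_{i+1}}\ip{\vec{l}_{i+1}}{\vec{x}_{i+1}}\bigr)
      &&\text{on } \Omega_i \cap \Omega_{i+1} \,,
  \end{align*}
  and let both be zero elsewhere. The two products are equal to
  \begin{equation*}
    \frac{\ip{\vec{x}_i}{M_i\vec{x}_{i+1}} - \ip{\vec{x}_i'}{M_i\vec{x}_{i+1}''}}{\|M_i\|}
  \end{equation*}
  and
  \begin{equation*}
    \|\vec{x}_{i+1}\|^2 - \|\vec{x}_{i+1}'\|^2 - \|\vec{x}_{i+1}''\|^2 + \ip{\vec{x}_{i+1}''}{\vec{x}_{i+1}'} \,,
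  \end{equation*}
  respectively. On the stated events both have real part at least~$\frac12$.
  By~\eqref{eq:perp} we get $|\alpha_i| \preceq |\tau_i| + \rho_i^2$ and
  $|\beta_i| \preceq \rho_i^2 + \rho_{i+1}^2$. Now \eqref{eq:moments} shows that
  $\E\alpha_i^2$ and $\E\beta_i^2$ are $\preceq J^{-2}$.

  \emph{Step 4: Distant errors are orthogonal.}
  Exchanging the lists $L_i$ and $L_{i+1}$ preserves the joint law of all lists and the
  event~$\Omega_i$. It turns $M_i$ into $M_i^*$, hence $\alpha_i$ into $-\alpha_i$, and it
  leaves $\alpha_{i'}$ unchanged if $|i-i'| \geq 2$. Thus $\E\alpha_i\alpha_{i'} = 0$ for
  such pairs. Similarly, exchanging $L_i$ with $L_{i+2}$ and $K_i$ with $K_{i+1}$
  exchanges the roles of $\vec{r}_i$ and~$\vec{l}_{i+1}$. This turns $\beta_i$ into
  $-\beta_i$ and leaves $\beta_{i'}$ unchanged if $|i-i'| \geq 3$. For
  $\gamma := \sum_{i=1}^{d-1}\alpha_i + \sum_{i=1}^{d-2}\beta_i$ we conclude
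  \begin{equation*}
    \E\gamma^2 \leq 6\sum_i \E\alpha_i^2 + 10\sum_i \E\beta_i^2 \preceq \frac{d}{J^2} \,.
  \end{equation*}

  \emph{Step 5: Conclusion.}
  All events $\Omega_i$ hold except with probability $\preceq d/J^2$. In that case,
  multiply the products that define the $\alpha_i$ and the~$\beta_i$. Every factor
  containing one of $\vec{x}_2,\ldots,\vec{x}_{d-1}$ occurs together with its conjugate.
  Using $\ip{\vec{l}_1}{\vec{x}_1}\,\vec{l}_1 = \vec{x}_1 - \vec{x}_1'$ and
  $\ip{\vec{r}_{d-1}}{\vec{x}_d}\,\vec{r}_{d-1} = \vec{x}_d - \vec{x}_d''$, we find
  \begin{equation*}
    \Phi = \ph(z_1) \cdot e^{\mathrm{i}\gamma} \cdot \ol{\ph(z_d)} \,, \qquad
    z_1 := (\vec{x}_1 - \vec{x}_1')(a_1) \,, \quad z_d := (\vec{x}_d - \vec{x}_d'')(a_d) \,,
  \end{equation*}
  provided that $z_1z_d \neq 0$. The entries of $L_1$ are exchangeable, so
  \begin{equation*}
    \E\bigl[|z_1 - 1|^2;\, \Omega_1\bigr]
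      = \E\bigl[\|\vec{x}_1 - \vec{x}_1' - 1\|^2;\, \Omega_1\bigr]
      \preceq \|\psi - 1\|^2 + \E\rho_1^2 \preceq \eps + \frac1J \,.
  \end{equation*}
  This also bounds the probability that $\Omega_1$ holds and $z_1 = 0$. The same applies
  to~$z_d$, and the lemma follows.
\end{proof}

\subsection{Main result for one-pass algorithms}

\begin{theorem}\label{thm:main}
  There are absolute constants $c_0, n_0 > 0$ such that for all $n \geq n_0$,
  $n \leq m \leq n^2$ and $t \geq 1$,
  \begin{equation*}
    \Ss(n,m,t) \geq \Sd(n,m,t)
      \geq c_0\left(n + \min\left\{m,\; \frac{n\sqrt{m}}{t},\; \frac{n^2}{t^{3/2}}\right\}\right) .
  \end{equation*}
\end{theorem}
\begin{proof}
  Write $S := \Sd(n,m,t)$. The bound $S \succeq n$ is standard. One player inserts the
  edges $\{1,i\}$ for $i$ in a subset of $\{3,\ldots,n\}$ and passes on the state and the
  step number. A second player inserts one edge $\{i,2\}$ and learns whether $i$ lies in
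  the subset. This index problem needs $\Omega(n)$ bits of one-way
  communication~\cite{KNR99}.

  It remains to show $S \succeq n s_*$ for
  $s_* := \min\{m/n,\, \sqrt{m}/t,\, n/t^{3/2}\}$. Let $\eps \in (0,\frac12)$ be a small
  absolute constant, to be fixed at the end. Let $\kappa > 0$ be small depending
  on~$\eps$, and put
  \begin{equation*}
    s := \lfloor \kappa s_* \rfloor, \quad
    j := \lceil \eps^2 s \rceil, \quad
    d := \lceil 2t \rceil + 1, \quad
    J := \bigl\lceil \sqrt{d}/\eps \bigr\rceil, \quad
    N := \Bigl\lfloor \frac{n}{12s} \Bigr\rfloor .
  \end{equation*}
  We may assume $s \geq \eps^{-3}$, since otherwise $s_*$ is bounded and the first
  paragraph applies. Then $j \leq 2\eps^2 s \leq s/2$. Moreover,
  \begin{equation*}
    N \geq \frac{n}{24s} \geq \frac{t^{3/2}}{24\kappa} \,,
    \qquad\text{while}\qquad 2dJ + 9J^2 \preceq \frac{t^{3/2}}{\eps^2} \,.
  \end{equation*}
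  By~\eqref{eq:edges},
  $\#G + 3 \preceq ns + t^2s^2/\eps^2 \leq (\kappa + \kappa^2/\eps^2)\,m$. For small
  $\kappa$, all conditions in~\eqref{eq:parameters} and the condition $\#G + 3 \leq m$ are
  therefore met.

  Suppose that $S \leq \eps^3 ns$, and take the two lists from Lemma~\ref{lem:padding}.
  Then
  \begin{equation*}
    k \preceq 1 + \frac{S + \log n}{n} \preceq \eps^3 s \,,
    \qquad\text{hence}\qquad
    \eta + \frac1J + \frac{d}{J^2} \preceq \eps \,.
  \end{equation*}
  The arrays $Z$ and $\phi$ of Section~\ref{sec:local} are independent of the lists
  $L_i,K_i$. We apply Lemma~\ref{lem:sync} conditionally on these arrays and then average
  with the help of Lemma~\ref{lem:link}. This gives
  $\E|\Phi - \phi_{a_1}\ol{\phi_{a_d}}|^2 \preceq \eps$. Define
  \begin{equation*}
    \wh{\theta} := \theta^{\bout}_{uv} \cdot Z(\bin,a_1,\bin') \cdot \Phi \cdot Z(a_d,\bout,\bout') \,.
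  \end{equation*}
  The last three factors approximate numbers whose product is
  $\phi_{\bin}\ol{\phi_{\bout}}$, and all factors lie in~$\T$. By Lemma~\ref{lem:link}
  and~\eqref{eq:ends},
  \begin{equation*}
    \E\bigl|\wh{\theta} - \theta_{uv}\bigr|^2 \leq C\eps
  \end{equation*}
  with a constant $C$ that depends on neither $\eps$ nor~$\kappa$.

  Only used triples enter~$\wh{\theta}$. Their link gadgets, the gadgets of the blocks and
  the reservoir bicliques are all contained in~$G$. For a fixed layout and route,
  $\wh{\theta}$ is thus a randomized function of $\vec{y}_G$, $\vec{y}^{\mathcal{Z}^1}$ and
  $\vec{y}^{\mathcal{Z}^2}$. We apply Lemma~\ref{lem:duality} with
  $\vec{z} = \vec{1}_{uv}$ to the vectors $\vec{1}_e$, $e \in G$, together with
  $\vec{\zeta}_1,\ldots,\vec{\zeta}_{2P}$. It bounds the total variation distance between
  the laws of $\vec{X} + \sum_i \sigma_i'\vec{\zeta}_i$ under $\chi = 0$ and under
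  $\chi = 1$, see~\eqref{eq:input}. By Jensen's inequality, the mean of this distance over
  the layout and the route is at most $\sqrt{C\eps}$. No function $\Psi$ as in
  Lemma~\ref{lem:padding} can then find $\chi$ with probability greater than
  $\frac12(1 + \sqrt{C\eps})$. For $\eps < 1/(25C)$ this is less than~$\frac35$, a
  contradiction. Hence $S > \eps^3 ns \succeq ns_*$.
\end{proof}

\begin{remark}
  The streams in Lemma~\ref{lem:padding} pass through multigraphs with polynomially large
  multiplicities. For linear sketches this makes no difference, so Theorem~\ref{thm:main}
  applies to every linear sketch of simple unweighted graphs. It does not cover non-linear
  algorithms that are only required to work if the graph is simple at all times. For other
  problems, such a promise is known to help~\cite{KP20}. Our bounds count bits, so they are
  not formally comparable with the bound in~\cite{CKL22} for real measurements of unlimited
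  precision.
\end{remark}

\section{Upper bounds for one and two passes}

The matching algorithms are known. We quote them in the form given
in~\cite[Secs~1 and~3]{FKN21}.

\begin{proposition}\label{prop:upper}
  The following algorithms exist and succeed with high probability.
  \begin{enumerate}[(a)]
    \item \textup{\cite{FKN21}} For $\alpha \in (0,1)$, a linear sketch with
      $\wt{O}(n^{1+\alpha})$ bits that yields a spanner of stretch~\eqref{eq:FKN}.
    \item \textup{\cite{KW14}} For every integer $\ell \geq 1$, a two-pass algorithm based
      on linear sketches that yields a $2^\ell$-spanner with $\wt{O}(n^{1+1/\ell})$ bits.
  \end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:complexity}
  For large $n$, all $n \leq m \leq n^2$ and all $t \geq 1$, both $\Sd(n,m,t)$ and
  $\Ss(n,m,t)$ are equal to
  \begin{equation*}
    n + \min\left\{m,\; \frac{n\sqrt{m}}{t},\; \frac{n^2}{t^{3/2}}\right\}
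  \end{equation*}
  up to a factor $(\log n)^{O(1)}$. In particular, for each $\alpha \in (0,1)$, the best
  stretch attainable on all $n$-vertex graphs with $\wt{O}(n^{1+\alpha})$ bits is
  $n^{\frac23(1-\alpha)}$ up to such a factor.
\end{corollary}
\begin{proof}
  The lower bound is Theorem~\ref{thm:main}. For the upper bound use
  Proposition~\ref{prop:upper}\,(a) with
  \begin{equation*}
    n^\alpha = (\log n)^{C}\max\bigl\{1,\, \min\{\sqrt{m}/t,\, n/t^{3/2}\}\bigr\}
  \end{equation*}
  and a sufficiently large constant~$C$. If this gives $\alpha \geq 1$, store all
  multiplicities modulo~$2$ instead. Alternatively, the graph can be recovered exactly from
  $O(m\log n)$ bits, namely from its syndrome with respect to a binary linear code of
  minimum distance greater than~$2m$.
\end{proof}

\begin{corollary}\label{cor:gap}
  For large $n$ we have $\Sd(n,m,t) \succeq m\,t^{-3/2}$. Moreover, for every $\gamma > 0$
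  there is a constant $t$ such that $t$-spanners of $n$-vertex graphs can be computed with
  $O(n^{1+\gamma})$ bits in two passes, whereas one pass requires $\Omega(n^2)$ bits.
\end{corollary}
\begin{proof}
  Since $m \leq n^2$, each term of the minimum in Theorem~\ref{thm:main} is at least
  $m\,t^{-3/2}$. For the second statement take $m = n^2$, and take $t = 2^\ell$ with
  $\ell > 1/\gamma$ in Proposition~\ref{prop:upper}\,(b).
\end{proof}

\begin{remark}
  We have not determined the logarithmic factor in Corollary~\ref{cor:complexity}. Filtser,
  Kapralov and Nouri also ask about protocols in which every vertex sends one message that
  depends on its neighbourhood. Theorem~\ref{thm:main} bounds the total length of these
  messages if they are linear. It does not settle the case of arbitrary messages.
\end{remark}

\appendix

\section{Information and concentration}
\label{sec:app}

We use the standard properties of entropy, see~\cite{CT06}. If $\vec{Y}$ consists of $M$
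observations, then
\begin{equation}\label{eq:entropy}
  \I(\vec{Y} \mid W) = h(\vec{Y} \mid W) - M\,h(\nu) \,.
\end{equation}
All these entropies are finite because $\frac12 \leq q \leq \frac32$. Part~(b) below is a
Han-type inequality. Its analogue for leverage scores appears in~\cite{CLMMPS15}.

\begin{lemma}\label{lem:info}
  In each expression below, let the noise of the observations before the bar be jointly
  independent of the observed values and of the conditioning variables.
  \begin{enumerate}[(a)]
    \item We have
      $\I(\vec{Y}_1,\vec{Y}_2 \mid W) = \I(\vec{Y}_1 \mid W) + \I(\vec{Y}_2 \mid \vec{Y}_1,W)$
      and
      \begin{equation*}
        \I(\vec{Y} \mid W) - \I(\vec{Y} \mid W,W') = I(W';\vec{Y} \mid W) \geq 0 \,.
      \end{equation*}
      This difference is at most $\log M$ if $W'$ takes at most $M$ values.
    \item For disjoint groups $\vec{Y}_1,\ldots,\vec{Y}_M$ of observations,
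      \begin{equation*}
        \sum_{i=1}^M \I\bigl(\vec{Y}_i \mid (\vec{Y}_l)_{l \neq i}, W\bigr)
          \leq \I(\vec{Y}_1,\ldots,\vec{Y}_M \mid W) \,.
      \end{equation*}
      If the summands are equal by symmetry, each is at most $1/M$ times the right-hand
      side.
    \item If $Y$ is an observation of $X$, then for every $\T$-valued function $f$,
      \begin{equation*}
        \tfrac{1}{32}\,\E\bigl|X - \E[X \mid W]\bigr|^2
          \leq \I(Y \mid W) \leq \tfrac14\,\E|X - f(W)|^2 .
      \end{equation*}
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (a) follows from~\eqref{eq:entropy}. For (b), bound the $i$-th summand by
  $\I(\vec{Y}_i \mid (\vec{Y}_l)_{l<i},W)$ and use the chain rule in~(a).

  In (c), $\I(Y \mid W)$ is the expected relative entropy of the law of $Y$ given $(X,W)$
  with respect to its law given~$W$. These laws have means $X/4$ and $\E[X \mid W]/4$. The
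  difference of the means is at most the $L_1$-distance of the densities, so Pinsker's
  inequality gives the lower bound. For the upper bound, replacing the second law by that of
  an observation of $f(W)$ can only increase the expected relative entropy. The relative
  entropy between observations of $x$ and $x'$ is at most their $\chi^2$-divergence, which is
  bounded by
  $2\int_\T \frac14\bigl(\Re(\ol{y}(x-x'))\bigr)^2\,\mathrm{d}y = \frac14|x-x'|^2$.
\end{proof}

We also need two consequences of classical tail bounds. Let $\mathcal{G}$ be a finite set of
functions $T \to [0,4]$, and let $A$ be a uniformly random subset of $T$ of given size.
Hoeffding's inequality for sampling without replacement~\cite{Hoe63} and a union bound give
\begin{equation}\label{eq:uniform}
  \E\max_{f \in \mathcal{G}}
    \Bigl|\frac{1}{\#A}\sum_{w \in A} f(w) - \frac{1}{\#T}\sum_{w \in T} f(w)\Bigr|
  \preceq \sqrt{\frac{\log(2\,\#\mathcal{G})}{\#A}} \,.
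\end{equation}
Next, let $F$ be a complex function of $M$ independent variables that changes by at most $D$
when one variable is changed. McDiarmid's inequality~\cite{McD89}, applied to the real and
imaginary parts, gives
\begin{equation}\label{eq:mcdiarmid}
  \E|F - \E F|^4 \preceq (MD^2)^2 .
\end{equation}

\end{document}
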